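\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\p}{\partial}
\newcommand{\eps}{\varepsilon}
\newcommand{\cN}{\mathcal N}
\newcommand{\one}{\mathbf 1}
\DeclareMathOperator{\Cp}{Cap}
\DeclareMathOperator{\cp}{cap}

\begin{document}

\title{Nonradial extinction in the two-phase Stefan problem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study how a grain of ice disappears in the two-phase Stefan problem, assuming neither symmetry nor monotonicity in time. If the grain shrinks to a point faster than the parabolic scale, and has a solid core of polynomial size along a sequence of times, we prove that it converges to an ellipsoid after rescaling. Its capacity follows a universal law, which we find together with the multiplicative constant. For two phases, sharp rates were known only for radial solutions, and in 2D our law is new even for them.

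We also prove that this way of melting is stable. In particular, every small nonradial perturbation of a melting ball of cold ice disappears as an ellipsoid, at the universal rate.
\end{abstract}

\maketitle

\section{Introduction}

The two-phase Stefan problem describes ice and water when heat diffuses through both of them. Its weak formulation is
\begin{equation}\label{eq}
\p_t(u-\chi)=\Delta u,\quad 0\le\chi\le1,\quad \chi=1\ \text{in}\ \{u<0\},\quad \chi=0\ \text{in}\ \{u>0\},
\end{equation}
where $u$ is the temperature and $\chi$ is the solid fraction. We call $I_t:=\{u(\cdot,t)\le0\}$ the ice at time $t$. The one-phase problem is the special case $u\ge0$.

The temperature is always continuous \cite{CE83,DiB82}, but the interface becomes singular when a piece of ice disappears. The following is known about this event.
\begin{itemize}
\item Herrero and Vel\'azquez \cite{HV97} constructed radial solutions whose radius at time $-t$ is of order $\sqrt t\,|\log t|^{-1/(n-2)}$ for $n\ge3$, and asked whether this is the general behavior. For $n=2$ the radius is $\sqrt t\,e^{-\sqrt{|\log t|/2}+O(1)}$, and this regime is stable under radial one-phase perturbations \cite{HR19}.

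\item Kriventsov and Weiss \cite{KW26} recently proved that all \emph{radial} solutions, with one or two phases, follow these rates. They find the exact constant for $n\ge3$, while for $n=2$ they have an error $o(\sqrt{|\log t|})$ in the exponent.

\item Fioravanti, Ros-Oton and Torres-Latorre \cite{FRT25} proved non-matching upper and lower bounds for nonradial \emph{one-phase} solutions, at the singular points in the lowest stratum $\Sigma_0$.

\item Formal asymptotics for the one-phase problem predict that the ice becomes an ellipsoid \cite{AHV01,MKR03,MKR05}.
\end{itemize}

The nonradial two-phase problem is out of reach of these works. The proofs in \cite{KW26} use the symmetry, and those in \cite{FRT25} use that the time integral of the temperature solves an obstacle problem. With two phases this is false: water may freeze again, and the ice need not decrease in time.

Here we settle the nonradial two-phase problem for all solutions such that
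\begin{equation}\label{H1}
\emptyset\ne I_t\subset B_{o(\sqrt{|t|})}\quad\text{as }t\uparrow0,
\end{equation}
and, for some $\beta\ge1$ and some sequence $t_k\uparrow0$,
\begin{equation}\label{H2}
\chi(\cdot,t_k)=1\quad\text{in }B_{|t_k|^\beta}.
\end{equation}
The first condition is the counterpart of belonging to $\Sigma_0$: it excludes needles and sheets of ice, which we do not treat. The second excludes ice that is mushy or porous around the origin. Both are implied by the conclusions below, so they characterize this type of extinction.

\subsection{The 2D case}

We denote by $\gamma$ Euler's constant.

\begin{thm}\label{thm1}
Let $u$ be a solution of \eqref{eq} in $Q_1\subset\R^{2+1}$ satisfying \eqref{H1} and \eqref{H2}, and set
\[\lambda_2(t):=2e^{-\frac{1+\gamma}2}\,\sqrt t\;e^{-\sqrt{|\log t|/2}}.\]
Then there is an ellipse $E$ centered at the origin, whose semiaxes add up to $2$, such that for every $\eps>0$ and all small $t>0$,
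\[(1-\eps)\lambda_2(t)E\subset\{u(\cdot,-t)\le0\}\subset(1+\eps)\lambda_2(t)E.\]
Moreover, $\chi(\cdot,-t)=1$ in the inner ellipse.
\end{thm}

The shape $E$ may depend on the solution, but the logarithmic capacity of the ice, which is asymptotic to $\lambda_2(t)$, does not.

The proof is built on the main idea of \cite{FRT25}. A comparison with self-similar solutions shows that the temperature around thin ice decays more slowly than any power. An auxiliary function going back to Caffarelli \cite{Caf77,Caf78} then turns this lower bound into a ball of ice. In our setting, the ball of ice is what \emph{produces} an obstacle problem. The negative temperature decays faster than any power, as observed for radial solutions in \cite{KW26}. Hence, inside a solid ball the integral of $u$ almost solves an obstacle problem, for a long but finite range of scales. We find a new solid ball within that range and start again, along doubly exponential scales.

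After that, we write the solution as a heat potential of the ice and derive an ODE for the rate. This last step is close in spirit to the method of \cite{KW26}.

\subsection{Higher dimensions}

\begin{thm}\label{thm2}
Let $u$ be a solution of \eqref{eq} in $Q_1\subset\R^{n+1}$, $n\ge3$, satisfying \eqref{H1} and \eqref{H2}, and set
\[\lambda_n(t):=\left(\frac{2(4\pi)^{n/2}}{(n-2)^2|\p B_1|}\right)^{\frac1{n-2}}\sqrt t\;|\log t|^{-\frac1{n-2}}.\]
Then there is an ellipsoid $E$ centered at the origin, with the Newtonian capacity of the unit ball, such that for every $\eps>0$ and all small $t>0$,
\[(1-\eps)\lambda_n(t)E\subset\{u(\cdot,-t)\le0\}\subset(1+\eps)\lambda_n(t)E.\]
Moreover, $\chi(\cdot,-t)=1$ in the inner ellipsoid.
\end{thm}

In any dimension, the hypotheses hold for ice of bounded eccentricity.

\begin{cor}\label{cor}
Let $n\ge2$. Assume that $\chi(\cdot,t)=1$ in $B_{\rho(t)}$ and $I_t\subset B_{K\rho(t)}$ for $t<0$, where $K$ is a constant and $0<\rho(t)\to0$ as $t\uparrow0$. Then \eqref{H1} and \eqref{H2} hold.
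\end{cor}

For radial solutions this recovers the theorem of \cite{KW26} when $n\ge3$. When $n=2$ it gives a finer rate, as they expected to be possible. We do not know whether \eqref{H1} implies \eqref{H2} for every solution that is classical for $t<0$.

\subsection{Stability}

Our last result shows that this behavior occurs for an open set of solutions.

\begin{thm}\label{thm3}
Let $n\ge2$, and let $u$ be a solution of \eqref{eq} in $B_1\times(-1,1)$ satisfying \eqref{H1} and \eqref{H2}, with $u(0,t)<0$ for $t<0$. Let $u_j$ be solutions converging locally uniformly to $u$.

Then, for $j$ large, $u_j$ satisfies \eqref{H1} and \eqref{H2} in a neighborhood of a point $(x_j,t_j)\to(0,0)$. In particular, its ice disappears there as an ellipsoid, at the rate $\lambda_n$.
\end{thm}

By Corollary \ref{cor}, one can take as $u$ any melting ball of ice at negative temperature. The perturbations $u_j$ need not have any symmetry or monotonicity.

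\subsection{Organization of the paper}

Section \ref{sec:prelim} collects the notation and some basic estimates. In Section \ref{sec:barriers} we control the temperature with self-similar barriers, and in Section \ref{sec:core} we propagate the solid core. Section \ref{sec:expansion} gives an expansion of the solution and the convergence to an ellipsoid. In Section \ref{sec:rates} we compute the rates and prove the main results.

\section{Preliminaries}\label{sec:prelim}

\subsection{Setting}

We write $Q_r(x,t)=B_r(x)\times(t-r^2,t]$ and $Q_r=Q_r(0,0)$. The heat kernel is $G(x,t)=(4\pi t)^{-n/2}e^{-|x|^2/4t}$, extended by zero for $t\le0$. In asymptotic statements $t=-r^2\uparrow0$, and $O(r^\infty)$ means $O(r^N)$ for every $N$.

A solution is a pair $(u,\chi)$, with $u\in L^\infty\cap H^1_{\rm loc}$, satisfying \eqref{eq} in the sense of distributions. The function $u$ is continuous, and caloric in $\{u\ne0\}$. By the equation, $\chi(\cdot,t)$ is weakly continuous in $t$. The problem is invariant under $u\mapsto u(rx,r^2t)$.

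Under \eqref{H1} we have $u(0,0)=0$, $\chi(\cdot,0)=0$, and $u(x,0)>0$ for $x\neq0$. After zooming in, we assume that $|u|\le1$ and that $u>0$ in $(\overline B_1\setminus B_{1/2})\times[-1,0]$. We set
\[V(t):=\int_{B_1}\chi(x,t)\,dx,\qquad v(t):=(4\pi|t|)^{-n/2}V(t).\]

The functions $u_\pm=\max\{\pm u,0\}$ are subcaloric. Thus $\mu_\pm:=(\Delta-\p_t)u_\pm$ are nonnegative measures, and
\begin{equation}\label{mu}
\p_t\chi=\mu_--\mu_+.
\end{equation}
As long as $u>0$ near $\p B_1$, the quantity $\sup u_-(\cdot,t)$ is nonincreasing, and
\begin{equation}\label{cold}
V(t_2)-V(t_1)\le\mu_-\big(B_1\times(t_1,t_2]\big)\le\int_{B_1}u_-(\cdot,t_1)\quad\text{for }t_1<t_2.
\end{equation}

\subsection{Estimates for the two-phase problem}

We need the De Giorgi-type lemma of \cite{DiB82}; see also \cite[Section 1.3]{Lia22}.

\begin{lem}[\cite{DiB82}]\label{lem:DG}
There is $c_0=c_0(n)>0$ with the following property. Let $0<\omega\le1$, and let $u\ge-\omega/4$ be a solution in $Q_1$. If $|\{u<\omega\}\cap Q_1|\le c_0\,\omega^{\frac{n+2}2}$, then $u\ge\omega/4$ in $Q_{1/2}$.
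\end{lem}

It implies that a very small amount of ice does not stop the propagation of positivity.

\begin{lem}\label{lem:harnack}
There is $c=c(n)>0$ with the following property. Let $0<\omega\le1$ and $\delta\le c\,\omega^{n+2}$. Let $u\ge-\delta$ be a solution in $Q_{4s}(x_0,t_0)$, with $\int_{B_{4s}(x_0)}\chi(\cdot,t)\le\delta s^n$ at all times. If $u(x_1,t_0-2s^2)\ge\omega$ for some $x_1\in B_s(x_0)$, then $u(x_0,t_0)\ge c\,\omega$.
\end{lem}

\begin{proof}
Assume $s=1$ and $(x_0,t_0)=(0,0)$. Testing with cutoff functions gives first $\mu_-(Q_3)\le C\delta$ and then, by \eqref{mu}, $\mu_+(Q_2)\le C\delta$. Let $H$ be caloric in $Q_2$ and equal to $u_+$ on the parabolic boundary. Then $H-u_+\ge0$ is the Green potential of $\mu_+$, so $\int_{Q_2}(H-u_+)\le C\delta$. By the Harnack inequality, $H\ge2c_1\omega$ in $Q_1$. Hence $|\{u<c_1\omega\}\cap Q_1|\le C\delta/\omega$, and Lemma \ref{lem:DG} applies.
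\end{proof}

Next we bound the amount of ice that can melt. For $\eta\le\frac12$, let $\cp(\eta):=\eta^{n-2}$ if $n\ge3$, and $\cp(\eta):=1/|\log\eta|$ if $n=2$.

\begin{lem}\label{lem:flux}
Let $2\rho\le R$, and let $\zeta$ be equal to $1$ in $B_\rho$, harmonic in $B_R\setminus\overline B_\rho$, and zero outside $B_R$. Then, for $t-R^2\le t'\le t$,
\[\left|\int\big(\chi(\cdot,t')-\chi(\cdot,t)\big)\zeta\right|\le C\cp(\rho/R)\,R^n\sup_{Q_R(0,t)}|u|.\]
\end{lem}

\begin{proof}
Test \eqref{eq} with $\zeta$, and use $\int\zeta+R^2\int|\Delta\zeta|\le C\cp(\rho/R)R^n$.
\end{proof}

\subsection{Ellipsoids}\label{sec:ell}

We recall two classical facts; see \cite{Div31,DF86}. First, for every positive definite matrix $A$ with trace $1$, there are an ellipsoid $E$ centered at the origin and a function $w_E\in C^{1,1}_{\rm loc}(\R^n)$ such that
\[w_E\ge0,\quad\{w_E=0\}=E,\quad\Delta w_E=1-\one_E,\quad\nabla w_E=Ax+O(|x|^{1-n}).\]
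The same holds for $\lambda E$ and $w_{\lambda E}=\lambda^2w_E(\cdot/\lambda)$. We normalize $E$ as in Theorems \ref{thm1} and \ref{thm2}, and we set $w_{0E}=\frac12Ax\cdot x$.

Second, the equilibrium measure of $E$ is the radial projection to $\p E$ of its normalized volume. Let $\Phi=\int_0^\infty G(\cdot,a)\,da$ be the Newtonian kernel. Integrating over the shells $s\,\p E$, we get
\begin{equation}\label{ell}
\int_E\Phi=\frac{n|E|}{2\Cp(E)}\quad\text{if }n\ge3,\qquad\int_E\log|y|\,dy=-\frac{|E|}2\quad\text{if }n=2,
\end{equation}
where $\Cp(E)=(n-2)|\p B_1|$.

\section{Self-similar barriers}\label{sec:barriers}

In this section we show that, around thin ice, the cold decays very fast and the heat very slowly. The lower barrier is a compactly supported version of the one in \cite[Section 5]{FRT25}.

\begin{lem}\label{lem:barrier}
For every $N\ge1$ there are $\eps,r_N\in(0,\frac1{10})$, depending only on $n$ and $N$, with the following property. If $I_t\subset B_{\eps\sqrt{|t|}}$ for all $t\in[-1,t_*]$, where $t_*<0$, then for $t=-r^2\in[-r_N^2,t_*]$ we have
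\[u(\cdot,t)\ge-Cr^N\quad\text{in }B_1,\qquad u(\cdot,t)\ge c\,r^{1/N}\quad\text{on }\p B_r.\]
The constants depend only on $n$, $N$, and a positive lower bound for $u(\cdot,-r_N^2)$ in $\overline B_{1/2}\setminus B_{2\eps r_N}$.
\end{lem}

\begin{proof}
Let $\Lambda_D$ and $\phi_D>0$ be the first Dirichlet eigenvalue and eigenfunction of $-\Delta+\frac y2\cdot\nabla$ in a bounded domain $D$. Then $\varphi_D=|t|^{\Lambda_D}\phi_D(x/\sqrt{|t|})$ is caloric in $\{x\in\sqrt{|t|}D\}$ and vanishes on its lateral boundary.

Take $D_1=B_{2\eps}$ and $D_2=B_R\setminus\overline B_{2\eps}$. As $\eps\to0$ and $R\to\infty$, the Gaussian Rayleigh quotient gives $\Lambda_{D_1}\to\infty$. It also gives $\Lambda_{D_2}\to0$, because a point has zero capacity. Fix $\eps$ and $R$ with $2\Lambda_{D_1}\ge N$ and $2\Lambda_{D_2}\le1/N$, and set $r_N=1/(2R)$. By comparison, $u_-\le C\varphi_{D_1}$ for $t\ge-1$ and $u\ge c\,\varphi_{D_2}$ for $t\ge-r_N^2$, in the respective cones.
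\end{proof}

\begin{cor}\label{cor:rough}
Assume \eqref{H1}. Then, for all $N,\alpha,\kappa>0$ and all small $r$,
\begin{gather}
u\ge-r^N\quad\text{in }B_1\times[-r^2,0],\label{neg}\\
u\ge r^\alpha\quad\text{in }(B_{3r}\setminus B_{\kappa r})\times[-3r^2,0],\label{pos}\\
V(-r^2)\ge r^{2n+3}.\label{mass}
\end{gather}
\end{cor}

\begin{proof}
After a dilation, Lemma \ref{lem:barrier} applies with any $N$ and all $t_*<0$. This gives \eqref{neg}, and \eqref{pos} follows from the Harnack inequality outside the ice. If \eqref{mass} failed, \eqref{cold} would give $V\le2r^{2n+3}$ in $[-r^2,0]$. Lemma \ref{lem:harnack}, with $s=r/4$ and $\omega=r$, would then yield $u(0,0)>0$.
\end{proof}

We now introduce the quantity that measures the temperature at scale $r$:
\[\theta(t):=-\int_t^0\!\!\int\chi(y,s)\,\Delta G(y,-s)\,dy\,ds.\]
Since $\Delta G(y,a)=-\frac n{2a}\big(1-\frac{|y|^2}{2na}\big)G(y,a)$, condition \eqref{H1} gives
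\begin{equation}\label{theta'}
-|t|\,\theta'(t)=\tfrac n2\,v(t)\big(1+o(1)\big).
\end{equation}

\begin{prop}\label{prop:theta}
Assume \eqref{H1}. Then $\theta$ is finite, and
\[\sup_{Q_r}|u|\le C\theta(-r^2),\qquad v=o(\theta).\]
In particular $\theta$ is slowly varying: $\theta(2t)/\theta(t)\to1$, $\theta(t)=r^{o(1)}$, and $\theta(s)\le C_\alpha(s/t)^\alpha\theta(t)$ for $s\le t$ and every $\alpha>0$.
\end{prop}

\begin{proof}
Let $\xi\in C_c^\infty(B_1)$, $0\le\xi\le1$, be equal to $1$ in $B_{1/2}$, and let $m(t)=\int(u-\chi)\,\xi\,G(\cdot,-t)$. By \eqref{eq},
\begin{equation}\label{m'}
m'(t)=\int\chi(\cdot,t)\,\Delta G(\cdot,-t)+O(r^\infty).
\end{equation}
Since $m(t)\to0$, we find that $\theta$ is finite and $m=\theta+O(r^\infty)$.

Let $\Theta(r)=\sup_{Q_r}|u|$ and $\bar\Theta(r)=\sup_{r\le R\le1}\frac rR\Theta(R)$. By \eqref{pos}, $\Theta(r)\ge\sqrt r$ for small $r$. By Lemma \ref{lem:flux} between the times $-r^2$ and $0$,
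\begin{equation}\label{vTheta}
v(-r^2)=o(\Theta(r)).
\end{equation}
Since $u_+$ is subcaloric, for $(x,t)\in Q_r$ we have
\[u_+(x,t)\le\int\xi(y)\,u_+(y,-4r^2)\,G(x-y,t+4r^2)\,dy+O(r^\infty).\]
Here $u_+(y,-4r^2)\le(2+|y|/r)\bar\Theta(r)$, so the region $|y|\ge Lr$ contributes at most $\frac14\bar\Theta(r)$ for a large fixed $L$. In $B_{Lr}$ the kernel is at most $CG(y,4r^2)$, so that region contributes at most $C(\theta+v)(-4r^2)+O(r^\infty)$. Using \eqref{neg}, \eqref{theta'} and \eqref{vTheta}, we obtain
\[\Theta(r)\le C_0\,\theta(-r^2)+\tfrac12\bar\Theta(r)\quad\text{for small }r.\]

Let $R\ge r$ attain the supremum in $\bar\Theta(r)$. Then $R\to0$ as $r\to0$, and $\bar\Theta(s)=\frac sR\Theta(R)$ for $s\in[r,R]$. Thus $\Theta(R)\le2C_0\theta(-R^2)$, while
\[\theta(-R^2)-\theta(-r^2)\le o(1)\int_r^R\bar\Theta(s)\frac{ds}s\le o(1)\,\Theta(R).\]
Hence $\Theta(r)\le\Theta(R)\le4C_0\theta(-r^2)$. Now \eqref{vTheta} gives $v=o(\theta)$, and \eqref{theta'} gives $|t|\theta'=o(\theta)$, which implies the remaining claims.
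\end{proof}

\section{The solid core}\label{sec:core}

Here we prove that a solid core, once present, persists up to the extinction time. Given a starting time $t_1$, we consider
\[W(x,t):=\int_{t_1}^tu_+(x,s)\,ds,\qquad\hat w(x,t):=\int_{t_1}^tu(x,s)\,ds.\]
The set $\{W(\cdot,t)=0\}$ is the ice that has not melted at any time in $[t_1,t]$.

\begin{lem}\label{lem:W}
Assume $\chi(\cdot,t_1)=1$ in $B_\rho$ and $u(\cdot,t_1)\ge-\delta$ in $B_1$. Then, for $t_1<t\le t_1+1$, and as long as $u>0$ near $\p B_1$:
\begin{itemize}
\item[(i)] $\hat w\le W\le\hat w+\delta$, and $0\le(\Delta-\p_t)\hat w\le1+\delta$ for $x\in B_\rho$.
\item[(ii)] $(\Delta-\p_t)W\ge1$ in $\{W>0,\ x\in B_\rho\}$. Thus, if $W(z)>0$ and $Q_s(z)\subset B_\rho\times(t_1,t]$, then $\sup_{Q_s(z)}W\ge\frac{s^2}{2n+1}$.
\item[(iii)] $\int_{\{W(\cdot,t)>0\}}\chi(\cdot,t)\le C\delta$.
\item[(iv)] If $W(\cdot,t)=0$ in an open set $U\subset B_\rho$, then $u\le0$ and $\chi=1$ in $U\times[t_1,t]$.
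\end{itemize}
\end{lem}

\begin{proof}
We have $u\ge-\delta$ for $t\ge t_1$, and $u(\cdot,t_1)\le0$ in $B_\rho$. Integrating \eqref{eq} gives $(\Delta-\p_t)\hat w=1-\chi-u(\cdot,t_1)$ in $B_\rho$, which proves (i).

In the same way, $(\Delta-\p_t)W(\cdot,t)=\mu_+(\,\cdot\times(t_1,t])$ in $B_\rho$. If $W(x_0,t)>0$, there is $s\in(t_1,t)$ such that $u(\cdot,s)>0$, and so $\chi(\cdot,s)=0$, near $x_0$. By \eqref{mu}, near $x_0$ we then have
\[\mu_+(\,\cdot\times(t_1,s])\ge\chi(\cdot,t_1),\qquad\chi(\cdot,t)\le\mu_-(\,\cdot\times(t_1,t]).\]
The first inequality gives the differential inequality in (ii). The growth estimate follows from the maximum principle for $W-\frac{|x-x_z|^2+t_z-t}{2n+1}$ in $\{W>0\}\cap Q_s(z)$. The second inequality and \eqref{cold} give (iii). In (iv) we have $\mu_+=0$, and hence $\p_t\chi\ge0$.
\end{proof}

The next result is a finite difference version of the gradient estimate in \cite[Section 6]{FRT25}. It needs only the one-sided information in (i) and (ii).

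\begin{prop}\label{prop:slide}
There is $\kappa_0=\kappa_0(n)>0$ such that the following holds for $r$ small, depending only on $n$. In the setting of Lemma \ref{lem:W}, assume $\rho\ge10r$, $t_1\le-4r^2$, $\delta\le r^{10}$, and
\[u\ge r^{1/4}\quad\text{in }(B_{3r}\setminus B_{\kappa_0r})\times[-3r^2,0].\]
If $W(y,s_0)=0$ for some $|y|\le r^2$ and $s_0\in[-r^4,0]$, then $W(\cdot,-r^2)=0$ in $B_{r^{3/2}/2}$.
\end{prop}

\begin{proof}
For each $s\le s_0$, the function $\hat w(\cdot,s)+\delta$ is nonnegative, is at most $\delta$ at $y$, and has Laplacian bounded by $3$ in $B_\rho$. By the elliptic Harnack inequality and gradient estimates,
\begin{equation}\label{growth}
W\le C_1(|x|^2+r^4),\qquad|\nabla\hat w|\le C_1r\qquad\text{in }B_{2r}\times(t_1,s_0].
\end{equation}
Fix $|x_0|\le r^{3/2}$ and $k=r^{1/3}$. For $(x,s)\in Q_r$, let $W_0(x,s)=W(x_0+x,-r^2+s)$ and
\[\Psi(x,s):=\hat w(y+x,s_0+s)+\delta-(1+2k)W_0(x,s)+k\,\frac{|x|^2-s}{2n+1}.\]
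In $\{W_0>0\}$ we have $(\Delta-\p_s)\Psi\le\delta-k<0$, and in $\{W_0=0\}$ we have $\Psi\ge0$. On the parabolic boundary of $Q_r$, \eqref{growth} gives
\[\Psi\ge\int_{-r^2+s}^{s_0+s}u_+(x_0+x,\tau)\,d\tau-2kW_0+\frac{kr^2}{2n+1}-Cr^{5/2}.\]
If $|x_0+x|\le\kappa_0r$ and $\kappa_0$ is small, then $W_0\le\frac{r^2}{4(2n+1)}$, so $\Psi\ge cr^{7/3}-Cr^{5/2}>0$. Otherwise the integral is at least $\frac12r^{9/4}$, so $\Psi\ge\frac12r^{9/4}-Cr^{7/3}>0$.

By the minimum principle, $\Psi(0,0)\ge0$, and hence $W(x_0,-r^2)\le\delta$. As $W$ is nondecreasing in time, $W\le r^{10}$ in $B_{r^{3/2}}\times(t_1,-r^2]$. We conclude by Lemma \ref{lem:W}(ii).
\end{proof}

\begin{cor}\label{cor:core}
Assume \eqref{H1} and \eqref{H2}. Then there is $t_1<0$ such that $u\le0$ and $\chi=1$ in $\{|x|<|t|,\ t_1\le t<0\}$.
\end{cor}

\begin{proof}
Start $W$ at a time $t_k$ as in \eqref{H2}, and let $\rho=|t_k|^\beta$. If $\rho$ is small, \eqref{neg} allows us to take $\delta=\rho^{16(2n+3)+1}$.

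Let $r\in[\rho^8,\rho^2]$. By \eqref{mass}, $V(-r^4)\ge\rho^{16(2n+3)}>C\delta$. So, by Lemma \ref{lem:W}(iii), $W(\cdot,-r^4)$ vanishes at some point of $I_{-r^4}\subset B_{r^2}$. By \eqref{pos}, Proposition \ref{prop:slide} applies. Together with Lemma \ref{lem:W}(iv), it gives $u\le0$ and $\chi=1$ in $B_{|t|}$ for all $t\in[-\rho^4,-\rho^{16}]$.

We now repeat the argument from the time $-\rho^4$, with $\rho^4$ in place of $\rho$, and iterate.
\end{proof}

From now on $W$ starts at this time $t_1$. In $B_{\sqrt r}$, it does not change if we start it at time $-\sqrt r$ instead. Thus Lemma \ref{lem:W}(iii) and \eqref{neg} give
\begin{equation}\label{compl}
\int_{\{W(\cdot,t)>0\}}\chi(\cdot,t)=O(r^\infty).
\end{equation}

Finally, we build a single function that plays the role of the solution of the obstacle problem at all scales. The case $t_*<0$ will be used only for Theorem \ref{thm3}.

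\begin{lem}\label{lem:w}
Let $t_1<t_*\le0$ and $M\ge2$. Assume that $u\le0$ and $\chi=1$ in $\{|x|<|t|,\ t_1\le t\le t_*\}$, and that $u\ge-C_0(|t|+|t_*|)^M$ for $t\in[t_1,0]$. Let $\langle x\rangle=\sqrt{|x|^2+t_*^2}$. Then there is a function $w$ in $\{\langle x\rangle<|t_1|/4\}\times(t_1,0)$ such that
\[(\p_t-\Delta)w=\chi-1+g,\qquad|w_t|\le|u|,\qquad w\le W,\]
and $|g|+|W-w|\le C\langle x\rangle^{M-1}$, with $C=C(n,M,C_0)$. If $t_*=0$, then $w(\cdot,t)$ vanishes near $x=0$ for every $t<0$.
\end{lem}

\begin{proof}
Let $\phi(x,t)=\phi_0(|t|/\langle x\rangle)$, where $0\le\phi_0\le1$ is smooth, equal to $1$ in $[0,2]$ and to $0$ in $[3,\infty)$. Set $w=\int_{t_1}^t\phi u\,ds$. Where $\phi\ne1$ we have $\chi=1$ and $u\le0$, and $u$ is caloric. Hence $W-w=\int_{t_1}^t\phi u_-\in[0,C\langle x\rangle^{M+1}]$, and
\[(\p_t-\Delta)(\phi u)=\p_t\chi+h,\qquad h=(\phi_t-\Delta\phi)u-2\nabla\phi\cdot\nabla u.\]
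The function $h$ is supported in $\{2\langle x\rangle\le|t|\le3\langle x\rangle\}$. There, interior estimates give $|h|\le C\langle x\rangle^{M-2}$. Integrating in time gives the equation, with $g=\int_{t_1}^th$.
\end{proof}

\section{Expansion of solutions at the extinction point}\label{sec:expansion}

In this section and in Section \ref{sec:ode} we assume \eqref{H1} and \eqref{H2}. We take $w$ from Lemma \ref{lem:w} with $t_*=0$, so that $|g|+|W-w|=O(|x|^\infty)$. Fix $r_0$ small, and let
\[U(x,t):=\int_{-r_0^2}^t\!\int G(x-y,t-s)\chi\,dy\,ds,\qquad\cN(x,t):=\int_{2t}^t\!\int G(x-y,t-s)\chi\,dy\,ds.\]
We denote by $T=T(x,t;y,s)$ the Taylor polynomial of $G(x-y,t-s)$ at $(x,t)=(0,0)$ of parabolic degree two:
\[T=G(y,-s)-x\cdot\nabla G(y,-s)+\tfrac12D^2G(y,-s)x\cdot x+t\,\Delta G(y,-s).\]

We will use the following bound repeatedly. Let $0\le f\le1$ have mass at most $\rho^n\le Cr^n$ at each time, and let $F$ be its heat potential over a time interval of length $Cr^2$. Then
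\begin{equation}\label{pot}
0\le F\le\int_0^{Cr^2}\min\{1,\rho^na^{-n/2}\}\,da\le C\rho r,\qquad|\nabla F|\le C\rho.
\end{equation}

\begin{prop}\label{prop:exp}
There is a positive definite matrix $A$ with trace $1$ such that, for $|x|\le r$ and $t=-r^2$,
\begin{align}
w&=\tfrac12Ax\cdot x+\int_{-r_0^2}^0\!\int\big(G(x-y,t-s)-T\big)\chi\,dy\,ds+O(r^{5/2}),\label{rep}\\
w&=\tfrac12Ax\cdot x+\theta(t)\Big(t+\frac{|x|^2}{2n}\Big)+\cN+o(\theta r^2),\label{exp}\\
\nabla w&=Ax+\nabla\cN+O(\theta r).\label{grad}
\end{align}
\end{prop}

\begin{proof}
\textit{Step 1.} We have $(\p_t-\Delta)(w-U)=-1+g$ in $Q_{r_0}$. By the pointwise Schauder estimate \cite{Wan92}, there is a polynomial $P$ of parabolic degree two, with $(\p_t-\Delta)P=-1$, such that $|w-U-P|\le Cr^{5/2}$ in $Q_{2r}$. By interior estimates, the gradient of this difference is $O(r^{3/2})$.

Since $\int v\,ds/|s|<\infty$, the polynomial $q:=P+\iint T\chi$ is well defined, and $(\p_t-\Delta)q=-1$. This gives \eqref{rep} with $q$ in place of $\frac12Ax\cdot x$.

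\textit{Step 2.} For $s<2t$, Taylor's formula gives
\begin{equation}\label{taylor}
|G(x-y,t-s)-T|+r\,|\nabla_x(G(x-y,t-s)-T)|\le Cr^3|s|^{-\frac{n+3}2}.
\end{equation}
By Proposition \ref{prop:theta}, these times contribute $Cr^3\int_{s<2t}v|s|^{-3/2}ds=o(\theta r^2)$ to the integral in \eqref{rep}, and $o(\theta r)$ to its gradient.

The times $s>2t$ contribute $\cN-\iint_{s>2t}T\chi$. The first two terms of $T$ give $o(\theta r^2)$, since $v=o(\theta)$. On the ice we have $D^2G=\frac1n\Delta G\,({\rm Id}+o(1))$, so the last two terms give $\theta(t)(t+\frac{|x|^2}{2n})+o(\theta r^2)$. The gradient of $\iint_{s>2t}T\chi$ is $O(\theta r)$. This proves \eqref{exp} and \eqref{grad}, again with $q$ in place of $\frac12Ax\cdot x$.

\textit{Step 3.} By \eqref{pot}, $\cN=o(r^2)$ and $\nabla\cN=o(r)$. Since $w(0,t)=0$ and $\nabla w(0,t)=0$, we deduce that $q=\frac12Ax\cdot x$, with ${\rm tr}\,A=1$.

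For $|x|=r$ the ice is at distance at least $r/2$ from $x$, so $\cN(x,t)\le Cr^2\sup_{[2t,t]}v=o(\theta r^2)$. As $w\ge-O(r^\infty)$, \eqref{exp} yields
\[\tfrac12Ax\cdot x\ge\theta r^2\big(1-\tfrac1{2n}-o(1)\big)>0.\]
Thus $A$ is positive definite.
\end{proof}

Let $E$ be the ellipsoid associated with $A$ in Section \ref{sec:ell}. We define $\lambda(t)$ by $|\lambda(t)E|=V(t)$, and we introduce the length
\[d(t):=r\sqrt\theta\quad\text{if }n\ge3,\qquad d(t):=r\sqrt{\theta/|\log\theta|}\quad\text{if }n=2.\]
Notice that $d/r$ is slowly varying and that $\theta r=o(d)$.

\begin{prop}\label{prop:ell}
There is $C_1$ such that $\lambda\le C_1d$ and $W(x,t)>0$ for $C_1d\le|x|\le r$. Moreover, for every $L>0$,
\[\|\chi(\cdot,t)-\one_{\lambda E}\|_{L^1}=o(d^n),\qquad\sup_{B_{Ld}}|W(\cdot,t)-w_{\lambda E}|=o(d^2).\]
\end{prop}

\begin{proof}
\textit{Step 1.} Since $\cN\ge0$ and $W\ge w$, \eqref{exp} gives $W>0$ for $Cr\sqrt\theta\le|x|\le r$. By \eqref{compl}, the ice outside $B_{Cr\sqrt\theta}$ has mass $O(r^\infty)$. Lemma \ref{lem:flux} between the times $t$ and $0$ then gives
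\[V(t)\le C\cp(\sqrt\theta)\,\theta r^n+O(r^\infty)\le Cd^n.\]
By \eqref{pot} and \eqref{grad}, $|\nabla w-Ax|\le Cd$ in $B_r$. Since $w(0,t)=0$, we get $W\ge w>0$ for $C_1d\le|x|\le r$. Hence
\begin{equation}\label{conf}
\int_{|x|\ge C_1d}\chi(\cdot,t)=O(r^\infty).
\end{equation}
We now split $\chi$ according to \eqref{conf}, and apply \eqref{pot} to the outer part. Then \eqref{grad} gives
\[|\nabla w-Ax|\le Cd^n|x|^{1-n}+o(d)\quad\text{for }4C_1d\le|x|\le r.\]

\textit{Step 2.} At each time, $\Delta w=1-\chi+w_t-g$, and $w_t-g=o(1)$ in $B_r$. So every sequence of times has a subsequence along which $d^{-2}w(d\,\cdot,t)\to w_\infty$ in $C^1_{\rm loc}$, and $\chi(d\,\cdot,t)\rightharpoonup\chi_\infty$ weakly. By Step 1 and \eqref{compl}, $\chi_\infty$ has compact support, and
\[w_\infty\ge0,\quad\Delta w_\infty=1-\chi_\infty,\quad\chi_\infty w_\infty=0,\quad\nabla w_\infty=Ax+O(|x|^{1-n}).\]
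By \eqref{conf}, $\lambda/d$ converges to a number $\lambda_\infty\ge0$ with $|\lambda_\infty E|=\int\chi_\infty$.

Let $h=w_\infty-w_{\lambda_\infty E}$. Then $-\Delta h=\chi_\infty-\one_{\lambda_\infty E}$ has compact support and zero mean, and $\nabla h\to0$ at infinity. Hence $h$ is bounded and $\nabla h=O(|x|^{-n})$. Integrating by parts,
\[\int|\nabla h|^2=\int h\,(\chi_\infty-\one_{\lambda_\infty E})=-\int\chi_\infty w_{\lambda_\infty E}-\int_{\lambda_\infty E}w_\infty\le0.\]
Since $h(0)=0$, we get $h\equiv0$ and $\chi_\infty=\one_{\lambda_\infty E}$. Finally, functions with values in $[0,1]$ that converge weakly to an indicator function also converge in $L^1_{\rm loc}$.
\end{proof}

\section{Extinction rates}\label{sec:rates}

\subsection{The equation for the rate}\label{sec:ode}

We will find $\lambda$ from the identity $w(0,t)=0$. First we show that, for recent times, the ice can be replaced by a fixed ellipsoid.

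\begin{lem}\label{lem:freeze}
For fixed $\eps\in(0,1]$,
\[\limsup_{t\uparrow0}\frac1{d^2}\left|\int_0^{\eps r^2}\!\!\int G(y,a)\big(\chi(y,t-a)-\one_{\lambda(t)E}\big)\,dy\,da\right|\]
is zero if $n\ge3$, and is at most $C\sqrt\eps$ if $n=2$.
\end{lem}

\begin{proof}
We apply Lemma \ref{lem:flux} with $\rho=2C_1d$ and $R=\max\{\sqrt a,2\rho\}$, where $0<a\le r^2$. By \eqref{conf},
\begin{equation}\label{dV}
|V(t-a)-V(t)|\le C\theta\cp(\rho/R)R^n+O(r^\infty).
\end{equation}
Fix $L$ large. For $a\le Ld^2$ the right-hand side is $o(d^n)$. Proposition \ref{prop:ell} then gives $\|\chi(\cdot,t-a)-\one_{\lambda(t)E}\|_{L^1}=o(d^n)$, and this range of $a$ contributes $o(d^2)$.

If $n\ge3$, the range $a\ge Ld^2$ contributes at most $C\int_{Ld^2}^\infty d^na^{-n/2}da=CL^{1-n/2}d^2$.

If $n=2$, we have $|\log\theta|\le C\log(r/\rho)\le C\frac rR\log(R/\rho)$. So \eqref{dV} gives $|V(t-a)-V(t)|\le Cd^2\sqrt a/r$ for $a\ge Ld^2$. Since $G(y,a)=\frac1{4\pi a}(1+O(d^2/a))$ in $B_{Cd}$, this range contributes at most
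\[C\int_{Ld^2}^{\eps r^2}\frac{d^2}a\Big(\frac{\sqrt a}r+\frac{d^2}a\Big)da\le Cd^2\Big(\sqrt\eps+\frac1L\Big).\]
In both cases we conclude by letting $L\to\infty$.
\end{proof}

\begin{prop}\label{prop:rate}
We have $\lambda(t)\asymp d(t)$, and $\lambda(t)/\lambda_n(|t|)\to1$ as $t\uparrow0$.
\end{prop}

\begin{proof}
Let $\sigma=|\log|t||$. Evaluating \eqref{exp} at $x=0$,
\begin{equation}\label{balance}
\cN(0,t)=(1+o(1))\,\theta r^2.
\end{equation}

\textit{Case 1: $n\ge3$.} By Lemma \ref{lem:freeze} and \eqref{ell}, $\cN(0,t)=\frac{n|E|}{2\Cp(E)}\lambda^2+o(d^2)$. Hence $\lambda/r=(1+o(1))\eta$, where $\eta^2:=\frac{2\Cp(E)}{n|E|}\theta$. By \eqref{theta'},
\[\frac{d\theta}{d\sigma}=-\frac n2(4\pi)^{-n/2}|E|\,\eta^n(1+o(1)),\]
that is,
\[\frac d{d\sigma}\,\eta^{2-n}=\frac{n-2}2(4\pi)^{-n/2}\Cp(E)\,(1+o(1)).\]
Integrating, and using $\Cp(E)=(n-2)|\p B_1|$, we obtain the claim.

\textit{Case 2: $n=2$.} Let $\ell=|\log\theta|$ and $\Lambda:=\log(4r^2/\lambda^2)-\gamma$. We have
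\[4\pi\int_0^bG(y,a)\,da=\log\frac{4b}{|y|^2}-\gamma+O(|y|^2/b).\]
Since $V=4\pi r^2v$, \eqref{ell} gives, for fixed $\eps$,
\begin{equation}\label{inner}
\int_0^{\eps r^2}\!\!\int_{\lambda E}G(y,a)\,dy\,da=vr^2\big(\Lambda+1+\log\eps+o(1)\big).
\end{equation}
Take $\eps=1$. As $\lambda\le C_1d$, we have $V\log(d/\lambda)=O(d^2)$. So Lemma \ref{lem:freeze} gives $\cN(0,t)=vr^2\log(r^2/d^2)+O(d^2)$. By \eqref{balance},
\[v=(1+o(1))\,\theta/\ell.\]
In particular $\lambda\asymp d$, and $v$ is asymptotic to a slowly varying function.

We now compute the next order. At $x=0$, \eqref{rep} reads
\[\theta r^2=\int_{-r_0^2}^t\!\int\big(G(y,t-s)-G(y,-s)-t\Delta G(y,-s)\big)\chi-\int_t^0\!\!\int G(y,-s)\chi+O(r^{5/2}).\]
The last integral is $vr^2(1+o(1))$. In the first one, write $s=t-\alpha r^2$. For fixed $\alpha>0$, the integral in $y$ is
\[v(t)\Big(\frac{1+\alpha}\alpha-1-\frac1{1+\alpha}+o(1)\Big)=v(t)\Big(\frac1{\alpha(1+\alpha)}+o(1)\Big).\]
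For $\alpha\ge\eps$ it is bounded by $C_\eps v(s)\alpha^{-2}\le C_\eps v(t)\alpha^{-3/2}$, by Taylor's formula in $t$. By dominated convergence, the range $\alpha\ge\eps$ contributes $vr^2(\log\frac{1+\eps}\eps+o(1))$. By Lemma \ref{lem:freeze} and \eqref{inner}, the range $\alpha\le\eps$ contributes $vr^2(\Lambda+1+\log\eps+O(\sqrt\eps)+o(1))$. Adding these terms and letting $\eps\to0$,
\begin{equation}\label{second}
\theta=v\,(\Lambda+o(1)).
\end{equation}

By \eqref{conf}, the factor $1+o(1)$ in \eqref{theta'} is in fact $1+O(\theta)$. Together with \eqref{second}, this gives $d\sigma/d\ell=\Lambda+o(1)$. On the other hand, $v=e^{-\Lambda-c_E}$ for a constant $c_E$, so \eqref{second} also gives $\Lambda=\ell+\log\ell-c_E+o(1)$. Integrating,
\[\sigma=\frac{\ell^2}2+\ell\log\ell-(1+c_E)\ell+o(\ell)=\frac{(\Lambda-1)^2}2+o(\Lambda).\]
Thus $\Lambda=\sqrt{2\sigma}+1+o(1)$. Since $\lambda=2r\,e^{-(\gamma+\Lambda)/2}$, the claim follows.
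\end{proof}

\subsection{Proof of the main results}

It remains to pass from convergence in measure to the two inclusions.

\begin{proof}[Proof of Theorems \ref{thm1} and \ref{thm2}]
By Proposition \ref{prop:rate}, we may use $\lambda(t)$ in place of $\lambda_n(|t|)$. Fix $\eps>0$ small.

By Proposition \ref{prop:ell}, $W=o(\lambda^2)$ in $\lambda(t)E$, at time $t$ and hence at all earlier times. By Lemma \ref{lem:W}(ii) and (iv), $u\le0$ and $\chi=1$ in $(1-\eps)\lambda(t)E$.

For the outer inclusion, suppose that $x_0\in I_t\setminus(1+3\eps)\lambda(t)E$, and let $D=(1+2\eps)\lambda(t)E$. For $s\in[(1+\eps)t,t]$, Propositions \ref{prop:ell} and \ref{prop:rate} give $W(\cdot,s)>0$ in $B_r\setminus D$. So, by \eqref{compl}, $\chi(\cdot,s)$ has mass $O(r^\infty)$ outside $D$.

Choose $\kappa=\kappa(\eps,E)$ so small that $B_{4\kappa|x|}(x)$ misses $D$ whenever $x\notin(1+3\eps)\lambda(t)E$. Starting from $(x_0,s_0)=(x_0,t)$, define
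\[x_{i+1}=(1+\kappa/2)x_i,\qquad s_{i+1}=s_i-2\kappa^2|x_i|^2,\]
and stop at the first $J$ with $|x_J|\ge\kappa r$. If $\kappa$ is small, all the cylinders $Q_{4\kappa|x_i|}(x_i,s_i)$ lie in the time interval $[(1+\eps)t,t]$. Moreover, $J\le C\log(r/\lambda)=o(|\log r|)$.

By \eqref{pos}, $u(x_J,s_J)\ge\sqrt r$. We apply Lemma \ref{lem:harnack} $J$ times, always with $\omega\ge c^J\sqrt r\ge r$ and $\delta=O(r^\infty)$. This gives $u(x_0,t)>0$, a contradiction.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
We have $u(0,0)=0$ and $\chi(\cdot,0)=0$. Apply Lemma \ref{lem:flux} between the times $t$ and $0$, with radii $K\rho(t)$ and $R=\max\{r,2K\rho(t)\}$. It gives $\rho(t)^n\le CR^n\sup_{Q_R}|u|=o(R^n)$. Hence $R=r$ and $\rho(t)=o(r)$, which is \eqref{H1}. Then \eqref{mass} gives $\rho(t)^n\ge cr^{2n+3}$, which implies \eqref{H2}.
\end{proof}

Finally, we prove the stability by induction on the scale.

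\begin{proof}[Proof of Theorem \ref{thm3}]
Fix $N=50n$, take $\eps$ from Lemma \ref{lem:barrier}, and let $\kappa=\frac14\min\{\eps,\kappa_0\}$. Constants may depend on $u$, but not on $j$ or on the time $t_*$ below.

\textit{Step 1. Choice of the point.} By the maximum principle, $u>0$ near the origin for $t>0$. By Theorems \ref{thm1} and \ref{thm2} and the strong maximum principle, $u<0$ in $\{|x|\le2|t|\}$ for small $t<0$. After zooming in, we may assume that this holds for $2t_1\le t<0$, that $I_t\subset B_{\eps\sqrt{|t|}/2}$ for $t\in[-1,0)$, and that $|u_j|\le1$ and $u_j>0$ near $\p B_1\times[-1,1]$.

Let $W_j=\int_{t_1}^t(u_j)_+$, and let $(x_j,t_j)$ be a point of $\{W_j=0,\ |x|\le|t_1|\}$ with the largest time. We have $u(0,t)<0$ for $t<0$, $W>0$ for $t>0$, and $W(x,0)>0$ for $x\ne0$. Hence $(x_j,t_j)\to(0,0)$. We translate this point to the origin. Then $W_j(0,0)=0$, and $W_j(\cdot,t)>0$ in $B_{|t_1|/2}$ for $t>0$.

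Call $t_*<0$ \emph{good} if the ice of $u_j$ lies in $B_{\eps\sqrt{|t|}}$ for $t\in[-1,t_*]$, and $u_j\le0$ and $\chi_j=1$ in $B_{|t|}$ for $t\in[t_1,t_*]$. Any fixed time is good when $j$ is large. We will find $r_1>0$ such that, for large $j$, if $t_*=-r_*^2$ is good and $r_*\le r_1$, then $t_*/4$ is good.

\textit{Step 2. The mass of the ice.} Let $t_*$ be good, and let $r\ge r_*$ be small. Lemma \ref{lem:barrier} and the maximum principle give $u_j\ge-C(|t|+|t_*|)^{N/2}$. By Lemma \ref{lem:W}(iii), started at time $-\sqrt r$,
\begin{equation}\label{stray}
\int_{B_{6r}\cap\{W_j(\cdot,t)>0\}}\chi_j(\cdot,t)\le Cr^{N/4}\quad\text{for }|t|\le32r^2.
\end{equation}
Letting $t\downarrow0$, the same bound holds for $\int_{B_{6r}}\chi_j(\cdot,0)$. So Lemma \ref{lem:flux} and \eqref{cold} give
\begin{equation}\label{Vj}
V_j(t)\le Cr^n\big(r+\sup_{Q_{6r}}|u_j|\big)\quad\text{for }t\in[-32r^2,0].
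\end{equation}

\textit{Step 3. Convexity.} Let $\omega_j(r)=\sqrt r+\sup_{Q_{2\sqrt r}}|u_j|$. Take $w_j$ and $g_j$ from Lemma \ref{lem:w} with $M=N/2$, and define $U_j$ as in Section \ref{sec:expansion}. The part of $g_j$ supported in $\{|x|<|t_*|\}$ has potential $O(r_*^5)$, and the rest is $O(|x|)$. So, as in Proposition \ref{prop:exp}, there is a polynomial $P_j$ such that $|w_j-U_j-P_j|\le Cr^{5/2}$ in $Q_{4r}$, for all $r\in[r_*,r_1]$.

Let $q_r=P_j+\iint_{s<-32r^2}T\chi_j$. We use \eqref{taylor} for $s<-32r^2$ and \eqref{pot} for $s>-32r^2$. By \eqref{Vj}, and since $v_j\le C$ for $s\le t_*$, we get
\begin{equation}\label{qr}
|w_j-q_r|\le C\omega_j(r)^{1/n}r^2\quad\text{in }Q_{4r}.
\end{equation}
The identity \eqref{m'} holds for $u_j$ up to time $t_*$, and it gives
\[|D^2q_r-D^2q_{r_1}|\le C\int_{-32r_1^2}^{-32r^2}v_j(s)\frac{ds}{|s|}\le C\omega_j(r_1).\]
Now $W_j\to W$ uniformly, and $W(\cdot,-r_1^2)=\frac12Ax\cdot x+o(r_1^2)$ in $B_{r_1}$. Choosing first $r_1$ small and then $j$ large, we can make $\omega_j(r_1)$ as small as we wish, and $D^2q_r\ge A/2$ for all $r\in[r_*,r_1]$.

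Suppose that $W_j(x,t)=0$ with $(x,t)\in Q_{4r}$. Then $w_j\le0$ at $(0,t)$ and at $(x,t)$, while $w_j(x/2,t)\ge-Cr^5$. By \eqref{qr} and the uniform convexity of $q_r$,
\begin{equation}\label{small}
|x|^2\le C\omega_j(r)^{1/n}r^2\le(\kappa r/2)^2.
\end{equation}

\textit{Step 4. Conclusion.} By \eqref{small} and \eqref{stray}, the ice in $B_{4r}\setminus B_{\kappa r/2}$ has mass at most $Cr^{N/4}$ during $[-16r^2,0]$. By Lemma \ref{lem:barrier}, $u_j\ge cr^{1/N}$ on $\p B_{\sqrt{12}\,r}\times\{-12r^2\}$. We apply Lemma \ref{lem:harnack} along chains of cylinders in this annulus, whose length depends only on $n$ and $\kappa$. If $r_1$ is small, we obtain
\[u_j\ge c_\kappa r^{1/N}\ge r^{1/4}\quad\text{in }(B_{3r}\setminus B_{\kappa r})\times[-3r^2,0],\quad\text{for all }r\in[r_*,r_1].\]
Also, $u_j>0$ for $|x|\ge r_1$ and $t\in[-r_1^2,0]$, by uniform convergence. So the ice lies in $B_{\kappa r_*}$ for $t\in[t_*,0]$. Moreover, Proposition \ref{prop:slide} applies at the scale $r_*/2$, with $(y,s_0)=(0,0)$ and starting time $-\sqrt{r_*}$. By Lemma \ref{lem:W}(iv), it gives $u_j\le0$ and $\chi_j=1$ in $B_{r_*^2}$ up to time $t_*/4$. Hence $t_*/4$ is good.

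By induction all negative times are good, which gives \eqref{H2} for $u_j$. It also gives $u_j(0,0)=0$, so $\omega_j(r)\to0$ as $r\to0$. Thus \eqref{small} and Step 4 hold with an arbitrarily small $\kappa$ at small enough scales, and this is \eqref{H1}.
\end{proof}

\end{document}
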